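\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Bor}{\mathcal{B}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\IA}{\mathbb{A}}
\newcommand{\IB}{\mathbb{B}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\VV}{\mathsf{V}}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}

\title[A ccc $\sigma$-ideal adding a minimal real]{A ccc $\sigma$-ideal with Borel base\\ that adds a minimal real}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{03E15; 03E40; 06E10; 28A12; 28A60}
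\keywords{ccc $\sigma$-ideal, Maharam submeasure, minimal real, Souslin forcing, simple complete Boolean algebra}

\begin{document}

\begin{abstract}
We construct in ZFC a non-zero Maharam submeasure on the Cantor cube $X$, vanishing on points, such that every Borel function on $X$ becomes injective after a null set and countably many fibers are removed. Its null sets form a ccc $\sigma$-ideal $\I$ with a $G_\delta$-base, and the algebra of Borel sets modulo $\I$ has no proper atomless complete subalgebra. Forcing with the compact sets outside $\I$ is Borel and $\sigma$-linked, and it produces a minimal extension of the ground model containing exactly one generic point. This answers Shelah's question whether a Souslin ccc forcing can add a minimal real. It also solves McAloon's problem on simple complete Boolean algebras within the class of ccc algebras.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

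The $\sigma$-ideals with analytic base that are preserved by all automorphisms of a good Cantor measure space were determined by Banakh, Ra\l owski and \.Zeberski in \cite{BRZ}. There are seven of them, and each is derived from cardinality, category or measure. This is one of several theorems (see also \cite{Sh94}, \cite{FZ}) suggesting that a definable $\sigma$-ideal with the countable chain condition must resemble the ideal $\M$ of meager sets or the ideal $\N$ of null sets. In this paper we construct such a $\sigma$-ideal which lacks a basic common feature of $\M$ and $\N$: it has no non-trivial Borel factors.

Throughout, $X=\{0,1\}^\w$ is the Cantor cube and $\Bor(X)$ is its Borel $\sigma$-algebra. A $\sigma$-ideal $\I$ on $X$ has a {\em Borel base} (a {\em $G_\delta$-base}) if its Borel ($G_\delta$) members are cofinal in it. It is {\em ccc} if every disjoint family of Borel sets outside $\I$ is countable. In that case the Borel sets modulo $\I$ form a complete Boolean algebra, denoted by $\Bor(X)/\I$.

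A {\em Maharam submeasure} on a Polish space is a finite, monotone, subadditive function $\nu$ on the Borel sets such that $\nu(A_n)\to0$ for every decreasing sequence of Borel sets $A_n$ with empty intersection. We call $\nu$ {\em diffuse} if it vanishes on singletons. The quotient by the null sets of $\nu$ is a {\em Maharam algebra}. The first Maharam algebra which is not a measure algebra was found by Talagrand \cite{Ta}.

A $\sigma$-ideal $\I$ has the {\em 1-1 or constant property} if every Borel map from a Borel set $A\notin\I$ to a Polish space is injective or constant on some Borel subset $B\notin\I$ of $A$; see \cite{SZ}, \cite{PZ}. The ideal of countable sets has this property, but it is not ccc. The ccc ideals $\M$, $\N$ and $\M\cap\N$ do not have it. Indeed, the map $x\mapsto(x(2n))_{n\in\w}$ has meager null fibers, and by the theorems of Fubini and Kuratowski--Ulam it is injective only on those Borel sets which are meager and null.

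This distinction lies behind two old problems. The first concerns {\em minimal reals}, that is, new reals $x$ such that no model of ZFC lies strictly between the ground model $\VV$ and $\VV[x]$. Sacks forcing adds such a real \cite{Sa}. Examples with the countable chain condition have been built by transfinite recursion under additional axioms, starting with Jensen's forcing in $L$ \cite{Jen}; see also \cite{JuS}. Shelah \cite[Problem 13.7]{Sh630} asked whether a minimal real can be added by a {\em Souslin} ccc forcing, i.e., one whose set of conditions, order and incompatibility relation are analytic.

The second problem is due to McAloon \cite{Mc}. An atomless complete Boolean algebra is {\em simple} if it has no proper atomless complete subalgebra. McAloon observed that Jensen's forcing gives a simple algebra in $L$, and asked for an example in ZFC. Jech and Shelah \cite{JeS} found one by a perfect tree forcing, which is not ccc. As far as we know, no ccc example was available in ZFC.

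Our main result is the following.

\begin{theorem}\label{main}
There is a non-zero diffuse Maharam submeasure on $X$ whose null sets form a ccc $\sigma$-ideal $\I$ with a $G_\delta$-base and with the following properties.
\begin{enumerate}
\item For every Borel map $f:X\to Y$ to a Polish space there are a countable set $Q\subset Y$ and a Borel set $Z\in\I$ such that $f$ is injective on $X\setminus(Z\cup f^{-1}(Q))$.
\item For every Borel map $h:X\to X$ there is a Borel set $Z\in\I$ such that $h(x)=x$ whenever both $x$ and $h(x)$ lie outside $Z$.
\end{enumerate}
\end{theorem}

This ideal settles both problems.

\begin{theorem}\label{simple}
The Maharam algebra $\Bor(X)/\I$ is simple. Moreover, there are continuum many pairwise non-isomorphic simple Maharam algebras.
\end{theorem}

\begin{theorem}\label{forcing}
Let $\IP$ be the family of compact sets $K\subset X$ with $K\notin\I$, ordered by inclusion. Then $\IP$ is a $\sigma$-linked $\w^\w$-bounding forcing whose set of conditions, order and incompatibility relation are Borel. If $x\in X$ is $\IP$-generic over $\VV$, then
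\begin{enumerate}
\item $x\notin\VV$, and the only models of ZFC between $\VV$ and $\VV[x]$ are $\VV$ and $\VV[x]$;
\item $x$ is the only point of $\VV[x]$ which is $\IP$-generic over $\VV$.
\end{enumerate}
\end{theorem}

The use of submeasures is no accident. A Souslin ccc forcing which adds an unbounded real adds a Cohen real \cite{Sh94}, and a minimal extension contains neither Cohen nor random reals. For definable ccc forcings, adding no unbounded reals leads to Maharam algebras \cite{FZ}.

The submeasure is constructed in Section~\ref{s2}. That section is an adaptation of Talagrand's construction \cite{Ta}, which builds on work of Roberts \cite{Ro} and Farah \cite{Fa}; another variant appears in \cite{PV}. Thin sets, the form of the weights, and the ideas of Lemmas~\ref{select}, \ref{estimate}, \ref{compact} and \ref{open} come from these papers. We give complete proofs, because our submeasure has none of the symmetry of Talagrand's: the generating sets of the $k$-th level are available only inside a prescribed clopen set $U_k$. Giving different parts of a tree different parameters is also the source of rigidity in \cite{JeS}.

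The main new step is made in Section~\ref{s3}. There we show that the absence of a level from a clopen set can be detected through {\em any} Borel map with null fibers. The three theorems are deduced in Sections~\ref{s4} and \ref{s5}.

Here are two direct consequences of Theorem~\ref{main}. The second one applies to countable dense subgroups of the automorphism group of a good Cantor measure space, and should be compared with the classification in \cite{BRZ}.

\begin{corollary}
\begin{enumerate}
\item For every Borel equivalence relation on $X$ with countable classes there is a Borel set $Z\in\I$ such that $X\setminus Z$ contains at most one point of each class.
\item Every countable group $\Gamma$ of homeomorphisms of $X$ preserves a proper ccc $\sigma$-ideal with a Borel base which contains all singletons and has the 1-1 or constant property.
\end{enumerate}
\end{corollary}

\begin{proof}
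(1) By the Lusin--Novikov theorem \cite[18.10]{Ke}, the relation is covered by the graphs of countably many Borel maps $X\to X$. Take the union of the sets which Theorem~\ref{main}(2) provides for these maps.

(2) By Theorem~\ref{main}(1), each of the ideals $\gamma(\I)$, $\gamma\in\Gamma$, has all the listed properties except for invariance. These properties are inherited by the countable intersection $\bigcap_{\gamma\in\Gamma}\gamma(\I)$, which is invariant.
\end{proof}

Simple algebras are rigid, so our examples leave the following open.

\begin{problem}
Is there a homogeneous Maharam algebra which adds a minimal real?
\end{problem}

\section{Maharam submeasures with a prescribed pattern}\label{s2}

In this section we associate a diffuse Maharam submeasure with each suitable sequence of clopen sets. We begin with notation.

An {\em $n$-cylinder} is a set $\{x\in X:x|n=s\}$ with $s\in\{0,1\}^n$. Let $\C_n$ be the finite algebra of unions of $n$-cylinders. For $E\subset X$, the smallest member of $\C_n$ containing $E$ is denoted by $[E]_n$. An {\em interval} is a non-empty finite set of the form $[m,n)\subset\w$.

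Put $M_0=2^{10}$ and define recursively
$$\theta_k=2^{2^{-k}},\qquad \alpha_k=\frac{2^{-k}}{\log_2M_k},\qquad N_k=M_k^2\,(32M_k)^{1/\alpha_k},\qquad M_{k+1}=M_kN_k.$$
The numbers $M_k$ and $N_k$ are powers of $2$, and $M_k^{\alpha_k}=\theta_k=\theta_{k+1}^2\le2$. For $1\le r\le N_k$ let
$$w_k(r)=\frac1{M_k}\Big(\frac{N_k}{r}\Big)^{\alpha_k}.$$
This function decreases in $r$, and $w_k(M_k^2)=32$. We shall use three of its properties:
\begin{itemize}
\item[(W1)] $w_k(r)\ge w_k(N_k)=1/M_k$;
\item[(W2)] if $w_k(r)\le16$, then $r>M_k^2$;
\item[(W3)] if $r'\ge r/M_k$, then $w_k(r')\le\theta_kw_k(r)\le2w_k(r)$.
\end{itemize}

A {\em pattern} is a sequence $\UU=(U_k)_{k\in\w}$ of sets $U_k\in\C_k$ such that $U_k=X$ for all even $k$. Fix a pattern for the rest of this section.

\begin{definition}\label{piece}
A {\em piece of level $k$} is a triple $P=(k,E,I)$ such that
\begin{itemize}
\item $I$ is a family of pairwise disjoint intervals in $[k,\infty)$ and $1\le|I|\le N_k$;
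\item $E\subset U_k$ and $E\in\C_d$, where $d=1+\max\bigcup I$;
\item $E$ is $k$-thin on every interval of $I$.
\end{itemize}
The {\em weight} of $P$ is $w_k(|I|)$, and $P$ is {\em supported in} $S\subset\w$ if $\bigcup I\subset S$. For a family $\F$ of pieces, $w(\F)$ is the sum of their weights and $\bigcup\F$ is the union of their sets $E$. We say that $\F$ {\em covers} every subset of $\bigcup\F$.

For $k\le m<n$, a set $E\subset X$ is {\em $k$-thin on} $[m,n)$ if there is no $m$-cylinder $C$ such that $C\setminus[E]_n$ is covered by a family of weight $<1$ consisting of pieces of levels $>k$ supported in $[m,n)$.
\end{definition}

This is a recursion on $n-k$: the notion of $k$-thinness on $[m,n)$ refers only to $l$-thinness on intervals $[m',n')$ with $k<l\le m'<n'\le n$.

Only finitely many pieces are supported in $[0,n)$, and their sets belong to $\C_n$. If $(k,E,I)$ is a piece and $\emptyset\ne I'\subset I$, then $(k,[E]_{d'},I')$, where $d'=1+\max\bigcup I'$, is also a piece. Indeed, $[E]_{d'}\subset U_k$ because $U_k\in\C_k$, and $[[E]_{d'}]_n=[E]_n$ for $n\le d'$. We call it the {\em restriction} of the original piece to $I'$. Its set contains $E$, and its weight can be estimated by (W3).

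For $k,m\in\w$ and $A\subset X$ let $\nu_{k,m}(A)\in[0,\infty]$ be the infimum of the weights of countable families which cover $A$ and consist of pieces of levels $\ge k$ supported in $[m,\infty)$. Put
$$\nu=\nu_{0,0}\quad\mbox{and}\quad\I_\UU=\{A\subset X:\nu(A)=0\}.$$
All these functions are monotone and countably subadditive, and $\nu\le\nu_{k,m}$. For compact $A$ finite covers suffice. By (W1), a family of weight $<1/M_p$ consists of pieces of levels $>p$, and such pieces are supported in $[p,\infty)$. Therefore
\begin{equation}\label{small}
\nu_{k,m}(A)=\nu(A)\quad\mbox{whenever}\quad\nu(A)<1/M_{\max\{k,m\}}.
\end{equation}

We first need a version of Roberts' selection lemma.

\begin{lemma}\label{select}
Suppose that each of the finite families $I_1,\dots,I_p$ consists of at least $p$ pairwise disjoint intervals. Then there are pairwise disjoint intervals $J_i\in I_i$, $1\le i\le p$.
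\end{lemma}

\begin{proof}
Choose an interval $J\in I_1\cup\dots\cup I_p$ with the least maximum, say $J\in I_i$, and put $J_i=J$. Any interval of another family which meets $J$ contains $\max J$, so each family has at most one such interval. Delete these intervals and apply induction to the other $p-1$ families.
\end{proof}

The next estimate shows, in particular, that $\nu$ is not zero.

\begin{lemma}\label{estimate}
Every $m$-cylinder $C$ satisfies $\nu_{k,m}(C)\ge8$ for all $k$.
\end{lemma}

\begin{proof}
Call a set $D\subset X$ {\em avoidable on} an interval $[a,b)$ if each $a$-cylinder contains a $b$-cylinder disjoint from $D$. Put $c_k=16/\theta_k$. Then $c_0=8$ and $c_k<\theta_{k+1}c_k=c_{k+1}<16$. We prove the following statement.
\smallskip

$(*_k)$ {\em Let $\F$ be a finite family of pieces of levels $\ge k$ with $w(\F)\le c_k$. Then there are a finite disjoint family $\J$ of intervals, each of which is an interval of some piece in $\F$, and sets $D_J$ avoidable on $J$, for $J\in\J$, such that $\bigcup\F\subset\bigcup_{J\in\J}D_J$.}
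\smallskip

Fix $p$, consider only families whose levels are $<p$, and use downward induction on $k\le p$. For $k=p$ the family is empty. Let $k<p$, and let $(k,E_i,I_i)$, $i<t$, be the pieces of level $k$ in $\F$. If $t=0$, then $(*_{k+1})$ applies, so assume that $t\ge1$. By (W1) and (W2),
$$t\le16M_k\quad\mbox{and}\quad|I_i|>M_k^2\ge64t.$$
Applying Lemma~\ref{select} with each $I_i$ listed $64$ times, we find pairwise disjoint intervals $J_{i,q}\in I_i$ for $i<t$ and $q<64$.

Every other piece $(l,E,I)\in\F$ has $l>k$, and hence $|I|>M_l\ge8t$. Call it {\em $q$-heavy} if more than half of its intervals are contained in members of $\{J_{i,q}:i<t\}$. A piece is $q$-heavy for at most one $q$. So we can fix $q$ such that the $q$-heavy pieces have total weight at most $16/64=1/4$. Write $J_i=J_{i,q}$.

For a $q$-heavy piece $(l,E,I)$ choose $i<t$ such that at least $|I|/(2t)\ge|I|/M_l$ of its intervals lie in $J_i$. Restrict the piece to these intervals and put the result into a family $\F_i$. By (W3), $w(\F_i)\le1/2$. If $J_i=[a,b)$, then $[E_i]_b\cup\bigcup\F_i$ belongs to $\C_b$, and it contains no $a$-cylinder because $E_i$ is $k$-thin on $J_i$. Thus $D_{J_i}=E_i\cup\bigcup\F_i$ is avoidable on $J_i$.

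Now let $(l,E,I)$ be a piece of level $l>k$ which is not $q$-heavy. An interval that meets $J_i$ without being contained in it contains $\min J_i$ or $\max J_i$. Hence at least $|I|/2-2t\ge|I|/4$ intervals of $I$ are disjoint from $\bigcup_{i<t}J_i$. Restrict the piece to these intervals. By (W3), the family $\F'$ of all such restrictions has weight at most $\theta_{k+1}c_k=c_{k+1}$. Apply $(*_{k+1})$ to $\F'$. The resulting intervals are disjoint from all $J_i$, and together with the $J_i$ they witness $(*_k)$.
\smallskip

Finally, let $\F$ be a finite family of pieces supported in $[m,\infty)$ with $w(\F)<8$. The intervals given by $(*_0)$ lie in $[m,\infty)$. Going through them from left to right, we shrink $C$ to a cylinder that misses all the sets $D_J$. So $\F$ does not cover $C$.
\end{proof}

Upper estimates for $\nu$ will come from the following notion. Let $k\le m$ and $V\in\C_k$. A clopen set $H$ is a {\em $(k,m)$-hole over $V$} if
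$$\nu_{k+1,m}(H\cap C)\ge1\quad\mbox{for every $m$-cylinder $C\subset V$.}$$

\begin{lemma}\label{holes}
Let $V\in\C_k$, $V\subset U_k$, and $k\le m_0<m_1<\dots<m_{N_k}$. If $H_i\in\C_{m_{i+1}}$ is a $(k,m_i)$-hole over $V$ for each $i<N_k$, then $\nu\big(V\setminus\bigcup_{i<N_k}H_i\big)\le1/M_k$.
\end{lemma}

\begin{proof}
Let $E=V\setminus\bigcup_iH_i$. Then $[E]_{m_{i+1}}\subset V\setminus H_i$. For an $m_i$-cylinder $C$, the set $C\setminus[E]_{m_{i+1}}$ contains $H_i\cap C$ if $C\subset V$, and equals $C$ otherwise. By the hypothesis and Lemma~\ref{estimate}, its $\nu_{k+1,m_i}$-value is at least $1$ in both cases. So $E$ is $k$-thin on each of the $N_k$ intervals $[m_i,m_{i+1})$. It is therefore the set of a piece of weight $1/M_k$.
\end{proof}

\begin{lemma}\label{points}
If $k$ is even, then every $(k+N_k)$-cylinder $C$ has $\nu(C)\le1/M_k$. Consequently, $\nu$ vanishes on singletons and all the functions $\nu_{l,m}$ are finite.
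\end{lemma}

\begin{proof}
Every $(m+1)$-cylinder $C'$ has $\nu_{0,m}(C')\ge4$. Otherwise, take a cover of $C'$ of weight $<4$ supported in $[m,\infty)$, and delete from each piece the interval containing $m$, if there is one. By (W2) and (W3) this gives a cover of weight $<8$ supported in $[m+1,\infty)$, contrary to Lemma~\ref{estimate}.

Fix $z\in C$. By the preceding paragraph, $\{x\in X:x(m)\ne z(m)\}$ is a $(k,m)$-hole over $X$ for every $m\ge k$. These holes miss $C$ when $m<k+N_k$, so Lemma~\ref{holes} with $m_i=k+i$ gives $\nu(C)\le1/M_k$. Finiteness follows from \eqref{small}, since $X$ is a finite union of cylinders with arbitrarily small values of $\nu$.
\end{proof}

The next three lemmas show that $\nu$ is a Maharam submeasure.

\begin{lemma}\label{compact}
Let $G\subset X$ be open. If $\nu_{k,m}(D)<1$ for every clopen set $D\subset G$, then $\nu_{k,m}(G)\le2$.
\end{lemma}

\begin{proof}
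Consider a piece $(l,E,I)$ of weight $<1$. Its {\em head} is its restriction to the first $\lceil|I|/2\rceil$ intervals, and its {\em tail} is its restriction to the remaining ones. By (W2) and (W3), both exist and have at most twice the original weight. For each $n$, either the head is supported in $[0,n)$ or the tail is supported in $[n,\infty)$.

Write $G$ as the union of an increasing sequence of clopen sets $D_j$. Cover $D_j$ by a finite family $\F_j$ of weight $<1$ consisting of pieces of levels $\ge k$ supported in $[m,\infty)$. Let $\F_j^-$ be the set of heads of these pieces.

If $i\le j$ and $D_i\in\C_n$, then $D_i$ is covered by those members of $\F_j^-$ which are supported in $[0,n)$. Indeed, otherwise some $n$-cylinder in $D_i$ misses all of them. This cylinder is then covered by tails supported in $[n,\infty)$, of total weight $<2$, which contradicts Lemma~\ref{estimate}.

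There are countably many pieces, so a subsequence of $(\F_j^-)$ converges pointwise to some set $\F$ of pieces. They have levels $\ge k$ and are supported in $[m,\infty)$. Each finite subset of $\F$ lies in some $\F_j^-$, whence $w(\F)\le2$. Since only finitely many pieces are supported in $[0,n)$, the preceding paragraph shows that $\F$ covers every $D_i$.
\end{proof}

\begin{lemma}\label{open}
For every open set $G\subset X$ and $\e>0$ there is a clopen set $D\subset G$ with $\nu(G\setminus D)<\e$.
\end{lemma}

\begin{proof}
Choose an even $k$ with $1/M_k<\e/2$, and put $\eta=\e/(2N_k)$. We claim that for every $m\ge k$ there are a clopen set $D\subset G$ and a $(k,m)$-hole $H$ over $X$ such that $\nu((H\cap G)\setminus D)<\eta$.

Let $C$ be an $m$-cylinder. If some clopen set $D_C\subset G\cap C$ has $\nu_{k+1,m}(D_C)\ge1$, put $H_C=D_C$. Otherwise, by Lemma~\ref{compact}, the set $G\cap C$ is covered by a family $\F$ of weight $<3$ consisting of pieces of levels $>k$ supported in $[m,\infty)$. Choose a finite subfamily $\F_C$ with $w(\F\setminus\F_C)<2^{-m}\eta$, and put $H_C=C\setminus\bigcup\F_C$ and $D_C=\emptyset$. Then $\nu(H_C\cap G)<2^{-m}\eta$, while $\nu_{k+1,m}(H_C)\ge8-3$ by Lemma~\ref{estimate}. The sets $H=\bigcup_CH_C$ and $D=\bigcup_CD_C$ prove the claim.

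Apply the claim $N_k$ times. Start with $m_0=k$, obtain $H_i$ and $D_i$ for $m=m_i$, and choose $m_{i+1}>m_i$ with $H_i\in\C_{m_{i+1}}$. For $D=\bigcup_iD_i$, Lemma~\ref{holes} gives
$$\nu(G\setminus D)\le\nu\Big(X\setminus\bigcup_iH_i\Big)+\sum_i\nu\big((H_i\cap G)\setminus D_i\big)<\frac1{M_k}+N_k\eta<\e.\qedhere$$
\end{proof}

\begin{lemma}\label{maharam}
Let $k,m\in\w$.
\begin{enumerate}
\item For every Borel set $A\subset X$ and $\e>0$ there are a compact set $K\subset A$ and a clopen set $D$ with $\nu_{k,m}(A\setminus K)<\e$ and $\nu_{k,m}(A\triangle D)<\e$.
\item On $\Bor(X)$, the function $\nu_{k,m}$ is a diffuse Maharam submeasure with the same null sets as $\nu$.
\item The family $\I_\UU$ is a proper ccc $\sigma$-ideal with a $G_\delta$-base, and the algebra $\Bor(X)/\I_\UU$ is atomless.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{small} and Lemma~\ref{points}, it suffices to consider $\nu$.

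(1) Call $A$ {\em regular} if for each $\e>0$ there are a compact set $K$ and an open set $G$ with $K\subset A\subset G$ and $\nu(G\setminus K)<\e$. Clopen sets are regular, and so are complements of regular sets.

Let $A_n$, $n\in\w$, be regular. Choose compact sets $K_n\subset A_n$ and open sets $G_n\supset A_n$ with $\sum_n\nu(G_n\setminus K_n)<\e/2$. By Lemma~\ref{open}, the set $G=\bigcup_nG_n$ contains a clopen set $D$ with $\nu(G\setminus D)<\e/2$. By compactness, $D\subset\bigcup_{n\le p}G_n$ for some $p$, and then $\nu(G\setminus\bigcup_{n\le p}K_n)<\e$. Hence $\bigcup_nA_n$ is regular.

Thus all Borel sets are regular. If $K$ and $G$ witness this for $A$ and $\e$, then any clopen set between $K$ and $G$ can serve as $D$ in (1).

(2) Let Borel sets $A_n$ decrease to the empty set. Choose compact sets $K_n\subset A_n$ with $\sum_n\nu(A_n\setminus K_n)<\e$. For some $p$ we have $\bigcap_{n\le p}K_n=\emptyset$. Then $A_p\subset\bigcup_{n\le p}(A_n\setminus K_n)$, so $\nu(A_p)<\e$.

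(3) The ideal is proper by Lemma~\ref{estimate}, and it has a $G_\delta$-base because $\nu$ is defined by open covers. For disjoint Borel sets $A_n$ we have $\nu(A_n)\le\nu(\bigcup_{i\ge n}A_i)\to0$, which implies the countable chain condition. Finally, if $\nu(A)>0$, choose $n$ such that every $n$-cylinder $C$ has $\nu(C)<\nu(A)$. Then at least two $n$-cylinders meet $A$ in sets outside $\I_\UU$.
\end{proof}

\section{Some properties of Borel maps with null fibers}\label{s3}

In this section we compare Borel images of the submeasures constructed above. The first lemma says that an intersection of $N_k$ large sets, placed at successive scales, is still large for the levels above $k$. By Lemma~\ref{holes}, it can nevertheless be small wherever level $k$ is available.

\begin{lemma}\label{product}
Let $1\le r\le N_k$ and $m_0<m_1<\dots<m_r$. For $j<r$ let $H_j\in\C_{m_{j+1}}$ satisfy $\nu_{k+1,m_j}(H_j\cap C)\ge2$ for all $m_j$-cylinders $C$. Then
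$$\nu_{k+1,m_0}\Big(C_0\cap\bigcap_{j<r}H_j\Big)\ge1\quad\mbox{for every $m_0$-cylinder $C_0$.}$$
\end{lemma}

\begin{proof}
Suppose that $C_0\cap\bigcap_jH_j$ is covered by a finite family $\F$ of weight $<1$ consisting of pieces of levels $>k$ supported in $[m_0,\infty)$. Divide $[m_0,\infty)$ into the $r+1$ blocks $[m_0,m_1),\dots,[m_{r-1},m_r),[m_r,\infty)$.

If $(l,E,I)\in\F$, then $|I|>M_l\ge M_kN_k\ge4r$. An interval of $I$ which does not lie in a single block contains one of the numbers $m_1,\dots,m_r$, so there are at most $r$ such intervals. Hence some block contains at least
$$\frac{|I|-r}{r+1}\ge\frac{|I|}{4r}\ge\frac{|I|}{M_l}$$
intervals of $I$. Restrict the piece to these intervals. By (W3), we obtain families $\F_0,\dots,\F_r$, each of weight $<2$, such that $\F_j$ is supported in the $j$-th block and $\bigcup\F\subset\bigcup_{j\le r}\bigcup\F_j$.

Let $j<r$, and suppose that an $m_j$-cylinder $C_j$ has been chosen. The set $(C_j\cap H_j)\setminus\bigcup\F_j$ belongs to $\C_{m_{j+1}}$ and is non-empty by the hypothesis. So it contains an $m_{j+1}$-cylinder $C_{j+1}$. The last cylinder $C_r$ lies in $C_0\cap\bigcap_jH_j$ and misses $\bigcup\F_j$ for all $j<r$. It is therefore covered by $\F_r$, which contradicts Lemma~\ref{estimate}.
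\end{proof}

To find such large sets among the preimages under a given map, we use the halving argument of Hobby and Rice \cite{HR}. It does not need additivity; compare \cite{SS}.

\begin{lemma}\label{halving}
For any diffuse Maharam submeasures $\psi_1,\dots,\psi_d$ on $[0,1]$ there is a Borel set $B\subset[0,1]$ such that $\psi_i(B)=\psi_i([0,1]\setminus B)$ for all $i\le d$.
\end{lemma}

\begin{proof}
Each point has neighborhoods with arbitrarily small values of $\psi_i$. By compactness, $\psi_i$ is uniformly small on short subintervals of $[0,1]$.

For $z=(z_0,\dots,z_d)$ in the unit sphere $S^d\subset\mathbb R^{d+1}$ put $t_j=\sum_{i<j}z_i^2$ for $0\le j\le d+1$, and let $B(z)$ be the union of those open intervals $(t_j,t_{j+1})$ for which $z_j>0$. If $z'$ is close to $z$, then $B(z)\triangle B(z')$ is covered by $2(d+1)$ short intervals. Since $|\psi_i(A)-\psi_i(A')|\le\psi_i(A\triangle A')$, the map
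$$S^d\to\mathbb R^d,\qquad z\mapsto\big(\psi_i(B(z))\big)_{i=1}^d,$$
is continuous. By the Borsuk--Ulam theorem it takes equal values at some antipodal points $z$ and $-z$. The set $B(-z)$ differs from $[0,1]\setminus B(z)$ by finitely many points, so $B=B(z)$ is as required.
\end{proof}

In the remaining two lemmas $\UU=(U_k)$ and $\UU'=(U'_k)$ are patterns, possibly equal. The functions defined from $\UU'$ are denoted by $\nu'$ and $\nu'_{k,m}$.

\begin{lemma}\label{key}
Let $k$ be even, and let $V,V'\in\C_k$ satisfy $V\cap U_{k+1}=\emptyset$ and $V'\subset U'_{k+1}$. Let $f,g:X\to[0,1]$ be Borel maps such that the fibers of $f$ belong to $\I_\UU$ and the fibers of $g$ belong to $\I_{\UU'}$. Then there is a Borel set $B\subset[0,1]$ with
$$\nu\big(V\setminus f^{-1}(B)\big)\le\frac2{M_k}\quad\mbox{and}\quad\nu'\big(V'\cap g^{-1}(B)\big)\le\frac2{M_k}.$$
\end{lemma}

\begin{proof}
We first show that for every $m>k$ there are a Borel set $T\subset[0,1]$ and a $(k,m)$-hole $H$ over $V$, with respect to $\UU$, such that
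\begin{equation}\label{step}
\nu\big(H\setminus f^{-1}(T)\big)\le\frac1{M_{k+1}}\quad\mbox{and}\quad\nu'\big(V'\cap g^{-1}(T)\big)\le\frac2{M_{k+1}}.
\end{equation}

Put $r=N_{k+1}$, $\eta=1/(rM_{k+1})$ and $m_0=m$. Suppose that $j<r$ and that $m_j$ is defined. For each $m_j$-cylinder $C$ consider the two functions
$$S\mapsto\nu_{k+2,m_j}\big(C\cap f^{-1}(S)\big)\quad\mbox{and}\quad S\mapsto\nu'_{k+2,m_j}\big(C\cap g^{-1}(S)\big).$$
By Lemma~\ref{maharam} and the assumption on the fibers, these are diffuse Maharam submeasures on $[0,1]$. By Lemma~\ref{estimate}, each of them gives $[0,1]$ a value at least $8$. Apply Lemma~\ref{halving} to all of them simultaneously. By subadditivity, we obtain a Borel set $T_j$ such that each of them is at least $4$ both on $T_j$ and on its complement.

By Lemma~\ref{maharam}(1) there are clopen sets $H_j$ and $H_j'$ with
\begin{equation}\label{approx}
\nu_{k+2,m_j}\big(H_j\triangle f^{-1}(T_j)\big)<\eta,\qquad
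\nu'_{k+2,m_j}\big(H'_j\triangle(X\setminus g^{-1}(T_j))\big)<\eta.
\end{equation}
Then for all $m_j$-cylinders $C$,
\begin{equation}\label{large}
\nu_{k+2,m_j}(H_j\cap C)\ge3\quad\mbox{and}\quad\nu'_{k+2,m_j}(H'_j\cap C)\ge3.
\end{equation}
Choose $m_{j+1}>m_j$ with $H_j,H_j'\in\C_{m_{j+1}}$, and continue. After $r$ steps put
$$T=\bigcap_{j<r}T_j\quad\mbox{and}\quad H=\bigcap_{j<r}H_j.$$

By \eqref{large} and Lemma~\ref{product}, applied with $k+1$ in place of $k$, we have $\nu_{k+2,m}(H\cap C)\ge1$ for every $m$-cylinder $C$. Since $V\cap U_{k+1}=\emptyset$, the pieces of level $k+1$ for $\UU$ do not meet $V$. Hence $\nu_{k+1,m}$ and $\nu_{k+2,m}$ agree on subsets of $V$, and $H$ is a $(k,m)$-hole over $V$. Moreover, $H\setminus f^{-1}(T)\subset\bigcup_j(H_j\setminus f^{-1}(T_j))$, so \eqref{approx} gives the first inequality in \eqref{step}.

On the other hand, by \eqref{large} each $H_j'$ is a $(k+1,m_j)$-hole over $V'$ with respect to $\UU'$. Since $V'\subset U'_{k+1}$, Lemma~\ref{holes} and \eqref{approx} give
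$$\nu'\big(V'\cap g^{-1}(T)\big)\le\nu'\Big(V'\setminus\bigcup_{j<r}H_j'\Big)+\sum_{j<r}\nu'\big(H'_j\cap g^{-1}(T_j)\big)\le\frac1{M_{k+1}}+r\eta=\frac2{M_{k+1}}.$$
This completes the proof of \eqref{step}.
\smallskip

Now repeat this construction $N_k$ times. Start with $n_0=k+1$, obtain sets $T^i$ and $H^i$ satisfying \eqref{step} for $m=n_i$, and choose $n_{i+1}>n_i$ with $H^i\in\C_{n_{i+1}}$. Put $B=\bigcup_{i<N_k}T^i$. As $k$ is even, $V\subset U_k$, so Lemma~\ref{holes} applies to the holes $H^i$. Recalling that $M_{k+1}=M_kN_k$, we get
$$\nu\big(V\setminus f^{-1}(B)\big)\le\nu\Big(V\setminus\bigcup_iH^i\Big)+\sum_i\nu\big(H^i\setminus f^{-1}(T^i)\big)\le\frac1{M_k}+\frac{N_k}{M_{k+1}}=\frac2{M_k}$$
and $\nu'(V'\cap g^{-1}(B))\le2N_k/M_{k+1}=2/M_k$.
\end{proof}

\begin{lemma}\label{singular}
Let $V,V'\subset X$ be clopen sets such that $V\cap U_l=\emptyset$ and $V'\subset U'_l$ for infinitely many odd $l$. Let $A\subset V$ and $A'\subset V'$ be Borel sets, and let $f:A\to Y$ and $g:A'\to Y$ be Borel maps to a Polish space, with fibers in $\I_\UU$ and $\I_{\UU'}$, respectively. Then there is a Borel set $B\subset Y$ such that
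$$A\setminus f^{-1}(B)\in\I_\UU\quad\mbox{and}\quad g^{-1}(B)\in\I_{\UU'}.$$
\end{lemma}

\begin{proof}
Extend $f$ and $g$ to Borel maps from $X$ to the disjoint union $Y\sqcup X$, using the identity map outside their domains. Compose the extensions with one Borel injection $\iota:Y\sqcup X\to[0,1]$. The resulting maps $\tilde f$ and $\tilde g$ still have null fibers.

Let $\Lambda$ be the infinite set of even $k$ such that $V,V'\in\C_k$, $V\cap U_{k+1}=\emptyset$ and $V'\subset U'_{k+1}$. For $k\in\Lambda$ let $B_k$ be the set given by Lemma~\ref{key} for $\tilde f$ and $\tilde g$. Let $\tilde B$ consist of the points lying in infinitely many $B_k$. Since $\sum_k1/M_k<\infty$, countable subadditivity gives $\nu'(V'\cap\tilde g^{-1}(\tilde B))=0$. The set $V\setminus\tilde f^{-1}(\tilde B)$ is the union of the sets
$$\bigcap_{k\in\Lambda,\ k\ge n}\big(V\setminus\tilde f^{-1}(B_k)\big),\qquad n\in\w,$$
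each of which is $\nu$-null. So $B=Y\cap\iota^{-1}(\tilde B)$ is as required.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s4}

Call a pattern $\UU$ {\em rich} if every clopen subset of $X$ equals $U_l$ for infinitely many odd $l$. To get one, take a sequence $(D_j)_{j\in\w}$ in which every clopen set occurs infinitely often. Put $U_{4j+1}=D_j$ if $D_j\in\C_{4j+1}$, and $U_{4j+1}=\emptyset$ otherwise. The sets $U_{4j+3}\in\C_{4j+3}$ may be arbitrary.

Fix a rich pattern $\UU$ and put $\I=\I_\UU$. By Lemmas~\ref{estimate} and \ref{maharam}, $\nu$ is a non-zero diffuse Maharam submeasure and $\I$ is a ccc $\sigma$-ideal with a $G_\delta$-base. By richness, for every clopen set $V$ the hypothesis of Lemma~\ref{singular} on the patterns holds with $\UU'=\UU$ and $V'=X\setminus V$.
\smallskip

(1) Let $f:X\to Y$ be a Borel map. The set $Q=\{y\in Y:f^{-1}(y)\notin\I\}$ is countable, because $\I$ is ccc. Put $A=X\setminus f^{-1}(Q)$. For a clopen set $V$, apply Lemma~\ref{singular} to the restrictions of $f$ to $A\cap V$ and to $A\setminus V$. We obtain a Borel set $B_V\subset Y$ such that
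$$Z_V=A\cap\big(V\triangle f^{-1}(B_V)\big)\in\I.$$
Let $Z\in\I$ be the union of these countably many sets. For $x\in A\setminus Z$ and every clopen set $V$, we have $x\in V$ if and only if $f(x)\in B_V$. So two points of $A\setminus Z$ with the same image lie in the same clopen sets, and hence coincide.
\smallskip

(2) Let $h:X\to X$ be a Borel map, and let $Q$ be the countable set of points whose fibers are not in $\I$. For a clopen set $V$ put
$$A_V=\{x\in V:h(x)\notin V\cup Q\}.$$
Apply Lemma~\ref{singular} to $h|A_V$ and to the inclusion map $X\setminus V\to X$. We obtain a Borel set $B_V\subset X$ such that both $A_V\setminus h^{-1}(B_V)$ and $B_V\setminus V$ belong to $\I$. Let $Z\in\I$ be the union of $Q$ and all these sets.

Suppose that $x,h(x)\notin Z$ and $h(x)\ne x$. Choose a clopen set $V$ containing $x$ but not $h(x)$. Then $x\in A_V$, and $x\notin Z$ implies that $h(x)\in B_V$. Thus $h(x)\in B_V\setminus V\subset Z$, a contradiction.\qed

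\section{Proofs of Theorems~\ref{simple} and \ref{forcing}}\label{s5}

Let $\I=\I_\UU$ for a rich pattern $\UU$, and put $\IB=\Bor(X)/\I$. The submeasure $\nu$ is well defined on $\IB$.

\begin{proof}[Proof of Theorem~\ref{simple}]
The algebra $\IB$ is atomless by Lemma~\ref{maharam}. Let $\IA$ be an atomless complete subalgebra of $\IB$. Below each non-zero element of $\IA$ there is an infinite disjoint sequence of non-zero elements of $\IA$, and $\nu$ tends to $0$ along it. Hence for every $n$ there is a maximal antichain in $\IA$ whose elements have submeasure $<2^{-n}$. It is countable, so it is represented by a Borel partition $(A_{n,i})_{i\in\w}$ of $X$, in which empty sets are allowed.

Define $f:X\to\w^\w$ by putting $f(x)(n)=i$ when $x\in A_{n,i}$. All fibers of $f$ belong to $\I$, and the class of $f^{-1}(B)$ lies in $\IA$ for every Borel set $B\subset\w^\w$. By Theorem~\ref{main}(1), $f$ is injective on a Borel set $X_0$ with $X\setminus X_0\in\I$. For any Borel set $A\subset X$, the injective Borel image $B=f(A\cap X_0)$ is Borel \cite[15.2]{Ke}, and $A\triangle f^{-1}(B)\subset X\setminus X_0$. Therefore $\IA=\IB$.

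For $S\subset\w$ let $\UU_S$ be the rich pattern of Section~\ref{s4} in which $U_{4j+3}=X$ for $j\in S$ and $U_{4j+3}=\emptyset$ for $j\notin S$. Let $\IB_S$ be the corresponding simple algebra. Suppose that $S'\setminus S$ is infinite and that $\Phi:\IB_S\to\IB_{S'}$ is an isomorphism. By Sikorski's theorem \cite[15.9]{Ke}, there is a Borel map $g:X\to X$ such that $\Phi$ sends the class of each Borel set $B$ to the class of $g^{-1}(B)$. In particular, the fibers of $g$ belong to $\I_{\UU_{S'}}$.

Apply Lemma~\ref{singular} to the patterns $\UU_S$ and $\UU_{S'}$, with $V=V'=X$, to the identity map and to $g$. It gives a Borel set $B$ with $X\setminus B\in\I_{\UU_S}$ and $g^{-1}(B)\in\I_{\UU_{S'}}$. This means that $\Phi(1)=0$, which is impossible. So an almost disjoint family of continuum many infinite sets $S$ yields pairwise non-isomorphic algebras $\IB_S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{forcing}]
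By Lemma~\ref{maharam}(1), $\IP$ maps onto a dense subset of $\IB\setminus\{0\}$. Two conditions $K,L$ are compatible exactly when $\nu(K\cap L)>0$. For a compact set $K$, the number $\nu(K)$ is the infimum of $\nu(D)$ over the countably many clopen sets $D\supset K$. It follows that $K\mapsto\nu(K)$ and $(K,L)\mapsto\nu(K\cap L)$ are Borel functions with respect to the Vietoris topology. Thus $\IP$, its order and its incompatibility relation are Borel.

By Lemma~\ref{maharam}(1), $\IP$ is the union of the countably many sets
$$\IP_D=\{K\in\IP:\nu(K\triangle D)<\nu(D)/2\},\qquad\mbox{$D$ clopen.}$$
If $K,L\in\IP_D$, then $\nu(K\cap L)\ge\nu(D)-\nu(D\setminus K)-\nu(D\setminus L)>0$. So $\IP$ is $\sigma$-linked. It is $\w^\w$-bounding because Maharam algebras are weakly distributive \cite{Ma}.

We use the standard description of forcing with a ccc $\sigma$-ideal \cite[Chapter 2]{Za}. A generic filter $G\subset\IB$ consists of the classes of the Borel sets coded in $\VV$ which contain a certain point $x$, the generic point, and $\VV[G]=\VV[x]$. A generic point avoids all Borel sets from $\I$ coded in $\VV$. Every point of $X$ in $\VV[x]$ equals $h(x)$ for some Borel map $h:X\to X$ coded in $\VV$.
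\smallskip

(1) We have $x\notin\VV$, since singletons belong to $\I$. Let $W$ be a model of ZFC with $\VV\subset W\subset\VV[G]$. By the intermediate model theorem \cite[15.43]{Je}, $W=\VV[G\cap\IA]$ for some complete subalgebra $\IA\subset\IB$ in $\VV$. Let $c\in\IA$ be the complement of the supremum of all atoms of $\IA$.

If $c\notin G$, then $G$ contains an atom of $\IA$, and $W=\VV$. Suppose that $c\in G$. The set $\{b\in\IB:b\wedge c\in\IA\}$ is a complete subalgebra of $\IB$. It is atomless, because it coincides with $\IA$ below $c$ and with $\IB$ below the complement of $c$. By Theorem~\ref{simple} it equals $\IB$. Hence $G=\{b\in\IB:b\wedge c\in G\cap\IA\}\in W$, and $W=\VV[x]$.
\smallskip

(2) Let $y\in\VV[x]$ be generic over $\VV$, and write $y=h(x)$ with $h$ coded in $\VV$. Working in $\VV$, take the set $Z\in\I$ given for $h$ by Theorem~\ref{main}(2). The conclusion of that theorem says that a certain Borel set is empty, so it remains true in $\VV[x]$. Both $x$ and $y$ are generic and hence lie outside $Z$. Therefore $y=x$.
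\end{proof}

\end{document}
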